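# Sampling Determinantal Point Processes with Matrix–Vector Products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Determinantal point processes are basic models of random repulsive sets, and they are usually sampled by factorising a matrix. We show that a process given by a real positive definite $n\times n$ matrix of condition number $\kappa$ can be sampled exactly with an expected $O(\sqrt\kappa\log(n\kappa))$ matrix–vector products, and that $\Omega(\min\{\sqrt\kappa,n\})$ products are necessary. For well-conditioned real kernels with exponential decay we also obtain a local exact sampler of linear expected cost.

## 1 Introduction

Determinantal point processes (DPPs) describe free fermions, random spanning trees and diverse subsets of data [18, 19]. In the form most used in computation, a positive definite $n\times n$ matrix $L$ defines a random set $S\subset\{1,\dots,n\}$ by
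$$
\mathbb P(S=T)=\frac{\det L_T}{\det(I+L)}. \tag{1.1}
$$

If $L$ has condition number $\kappa$, one can solve $Lx=b$, or sample a Gaussian vector with covariance $L$, using $\sqrt\kappa$ products $x\mapsto Lx$, up to logarithmic factors. It is natural to ask whether (1.1) can be sampled at the same cost. As far as we know, this has been open even for bounded $\kappa$. When $|S|$ is of order $n$, the existing general samplers with proven accuracy either factorise a matrix of that order or solve on the order of $n$ linear systems (see §1.2).

We answer the question affirmatively. Let $L$ be real, let $u$ be uniform in $[0,1)^n$, and put $\psi(t)=\int_0^t\lfloor s\rfloor\,ds$. Let $x^*$ minimise the convex energy
$$
E_u(x)=\tfrac12(x-u)\cdot L(x-u)+\sum_{i=1}^n\big(\psi(x_i)-u_ix_i\big). \tag{1.2}
$$
We prove that
$$
S=\{i: x_i^*\notin\mathbb Z\}\quad\text{has exactly the law (1.1)}, \tag{1.3}
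$$
and that $S$ can be identified with certainty after an expected $O(\sqrt\kappa\log(n\kappa))$ products with $L$.

This has several consequences.

1. For bounded $\kappa$, a dense DPP can be sampled in expected time $O(n^2\log n)$, which is nearly linear in the input size.
2. A sparse one can be sampled in nearly linear time, whatever its sparsity pattern.
3. Together with a lower bound, the result determines the number of products needed to sample (1.1) as $\min\{\sqrt\kappa,n\}$, up to one logarithmic factor.
4. For a real finite-range tight binding model at any fixed positive temperature, the occupation of a site in an exact sample can be computed with bounded expected work, independently of the system size.

### 1.1 Outline

Section 2 represents every real DPP, symmetric or not, by the solution of a piecewise linear equation with a random right-hand side. Section 3 turns this into exact samplers, and Section 4 proves the lower bound. Section 5 treats structured and local kernels. Complex Hermitian kernels require a different construction, given in Appendix A.

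### 1.2 Further remarks

**Earlier samplers.** The spectral algorithm [18, 19] and the elimination algorithm [24] take $O(n^3)$ operations. Elimination also benefits from small separators, when they exist. For samples of size $k\ll n$ there are faster methods [11], and [2] reaches $\widetilde O(nk^{\omega-1})$, where $\omega$ is the matrix multiplication exponent. For $k$ proportional to $n$ this is $\widetilde O(n^\omega)$.

Markov chains that exchange single points mix rapidly [3], and their steps can be implemented with matrix–vector products [20]. However, they need at least of order $k$ steps. Almost linear time is known for spanning trees [25], by methods that use the graph structure.

**Tilings and Jacobians.** The geometry of Section 2 has close precedents. Periodic tilings by parallelepipeds whose volumes are the terms of a determinant expansion occur in the theory of quasicrystals [23], in a geometric proof of the matrix–tree theorem [1], and in a general signed form in [12]. Theorem 2.1 is a probabilistic statement of this kind. Representing a fermion determinant as a Jacobian goes back to Nicolai [22].

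The closest sampling methods are [13, 15]. They locate a random point in a tiling of a zonotope by convex programming, and they need a Markov chain to produce that point. In our periodic formulation the random point is simply $u$.

**Scope.** We count arithmetic operations on real numbers, including integer parts and draws of uniform variables. The bounds are useful when the condition number is moderate. Section 4 shows that some such restriction cannot be avoided when the matrix is accessed through products.

### 1.3 Notation

We assume $n\ge2$ and write $\Lambda=\{1,\dots,n\}$. For $T\subset\Lambda$, $D_T$ is the coordinate projection onto $T$, and $A_T$ is the principal submatrix of a square matrix $A$. The Euclidean, operator and Frobenius norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$. Scalar functions act on vectors coordinatewise.

### 1.4 List of assumptions

| Label | Stated in | Content |
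|---|---|---|
| **K** | §2.1 | the marginal kernel stays away from $0$ and $I$ |
| **L** | §2.1 | $L$ has condition number at most $\kappa$ after diagonal scaling |
| **D** | §5.2 | the kernel decays exponentially (used only in §5.2) |

## 2 An exact representation

### 2.1 Determinantal processes

A matrix $K$ is a *kernel* if there is a random set $S\subset\Lambda$ with $\mathbb P(A\subset S)=\det K_A$ for all $A$. Define
$$
Q=2K-I,\qquad M_T=KD_T+(I-K)(I-D_T)=\tfrac12\big(I+Q(2D_T-I)\big).
$$
Linearity of the determinant in each column gives $\sum_{T\supset A}\det M_T=\det K_A$. By Möbius inversion, $K$ is a kernel if and only if all $\det M_T$ are non-negative, and then
$$
\mathbb P(S=T)=\det M_T,\qquad \sum_T\det M_T=1. \tag{2.1}
$$
For $K=(I+L)^{-1}L$ this is (1.1).

Our algorithms use one of the following assumptions.

**K.** $K$ is real and $\|Q\|\le1-2\delta$ for a known $\delta\in(0,\frac12]$.

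**L.** $L$ is real symmetric and $\kappa^{-1}\Delta\le L\le\Delta$ for a known $\kappa\geq1$ and a known matrix $\Delta=\operatorname{diag}(\Delta_i)$ with $\Delta_i>0$.

**Remark 2.1.** (i) A matrix satisfying **K** is a kernel, because $\det(I+A)>0$ for real $A$ with $\|A\|<1$. It need not be symmetric. If it is, then **K** means $\delta I\le K\le(1-\delta)I$.

(ii) When $\Delta$ is scalar, **L** bounds the usual condition number. Allowing general $\Delta$ means that arbitrary positive weights on the individual points do not affect our bounds.

### 2.2 The staircase equation

Let
$$
g(t)=\operatorname{dist}(t,2\mathbb Z),\qquad p(t)=\tfrac12(t+g(t)),\qquad q(t)=\tfrac12(t-g(t)).
$$
The curve $(p,q)$ is a staircase: for $j\in\mathbb Z$ and $\theta\in[0,1]$,
$$
(p,q)(2j+\theta)=(j+\theta,\,j),\qquad (p,q)(2j+1+\theta)=(j+1,\,j+\theta). \tag{2.2}
$$
For $v\in\mathbb R^n$ put
$$
\Phi(v)=Kp(v)+(I-K)q(v)=\tfrac12\big(v+Qg(v)\big),\qquad S(v)=\{i:\lfloor v_i\rfloor\text{ is even}\}.
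$$

**Theorem 2.1.** *Let $K$ be a real kernel and let $u$ be uniform in $[0,1)^n$. Almost surely the equation*
$$
\Phi(v)=u \tag{2.3}
$$
*has exactly one solution. The set $S(v)$ is determinantal with kernel $K$. The vector of fractional parts of $v$ is uniform in $[0,1)^n$ and independent of $S(v)$.*

*Proof.* The map $v\mapsto2u-Qg(v)$ is continuous and has bounded range. By Brouwer's theorem, (2.3) has at least one solution for every $u$.

Let $C_T$ be the unit cube whose $i$th side is $[0,1)$ for $i\in T$ and $[1,2)$ for $i\notin T$. The cubes $C_T+2k$, with $T\subset\Lambda$ and $k\in\mathbb Z^n$, partition $\mathbb R^n$. By (2.2), $\Phi$ is affine on $C_T$ with matrix $M_T$. Moreover $\Phi(v+2k)=\Phi(v)+k$.

For a Borel set $A\subset C_T$, let $N_A(u)$ count the solutions of (2.3) in $A+2\mathbb Z^n$. If $\det M_T=0$, then $N_A$ vanishes outside a countable union of hyperplanes. Otherwise $N_A(u)=\sum_k\mathbf 1_{\Phi(A)}(u-k)$. Since $\det M_T\ge0$, both cases give
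$$
\int_{[0,1)^n}N_A(u)\,du=\det M_T\,\operatorname{vol}(A). \tag{2.4}
$$

By (2.1), the total number of solutions $\sum_TN_{C_T}$ has integral one. It is everywhere at least one, so it equals one almost everywhere. The left side of (2.4) is therefore $\mathbb P(v\bmod2\in A)$. As $S(v)=T$ exactly when $v\bmod2\in C_T$, the remaining claims follow. ∎

**Example 2.1.** If $K$ is diagonal, then almost surely $i\in S(v)$ if and only if $u_i<K_{ii}$. Thus (2.3) extends the usual way of drawing independent Bernoulli variables.

### 2.3 Variational form

**Lemma 2.1.** *Let $L$ be real symmetric and positive definite, and let $K=(I+L)^{-1}L$. Then $E_u$ has a unique minimiser $x^*$, and there is a solution $v$ of (2.3) with*
$$
x^*=p(v),\qquad u-L(x^*-u)=q(v). \tag{2.5}
$$
*In particular, (1.3) holds.*

*Proof.* The function $\psi$ is convex, so $E_u$ is strongly convex. Its minimiser satisfies $[u-L(x^*-u)]_i\in\partial\psi(x_i^*)$ for each $i$. The graph of $\partial\psi$ is the staircase (2.2), which gives (2.5) for some $v$.

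It follows that $Lp(v)+q(v)=(I+L)u$, which is (2.3). Almost surely no $v_i$ is an integer, and then $S(v)=\{i:p(v_i)\notin\mathbb Z\}$. ∎

## 3 Exact sampling

The sample depends only on which unit cube contains $v$, and by Theorem 2.1, $v$ is unlikely to lie near a face. An approximate solution with a known error bound will therefore usually determine the sample. Both algorithms below return $S(v)$ whenever they stop, so their stopping rules introduce no bias.

### 3.1 Products with the marginal kernel

Draw $u$ and iterate
$$
v^0=2u,\qquad v^{t+1}=2u-Qg(v^t). \tag{3.1}
$$
Put $e_t=\sqrt n\,(1-2\delta)^t$. Let $\tau$ be the first $t$ with $\operatorname{dist}(v_i^t,\mathbb Z)>e_t$ for all $i$, and return $S(v^\tau)$.

**Theorem 3.1.** *Under **K**, the output is exactly determinantal with kernel $K$, and*
$$
\mathbb P(\tau>t)\le4n^{3/2}e^{-2\delta t}.
$$
*Each step uses one product with $K$ and $O(n)$ other operations. The expected number of steps is $O(\delta^{-1}\log n)$.*

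*Proof.* Since $g$ is 1-Lipschitz, (3.1) is a contraction with factor $1-2\delta$. Its fixed point $v$ solves (2.3), and $|v^0-v|=|Qg(v)|\le\sqrt n$. Hence $|v^t-v|\le e_t$, and so $\lfloor v^\tau\rfloor=\lfloor v\rfloor$.

If $\tau>t$, then $\operatorname{dist}(v_i,\mathbb Z)\le2e_t$ for some $i$. By Theorem 2.1 this has probability at most $4ne_t$. ∎

**Remark 3.1.** Exact sampling does not require exact products. Replace $e_t$ by $\sqrt n(1-\delta)^t$, and suppose that $Qg(v^t)$ is computed with error at most $\delta e_t$. Then $|v^t-v|\le e_t$ still follows by induction, and the theorem holds with $e^{-\delta t}$ in place of $e^{-2\delta t}$.

### 3.2 Products with the matrix $L$

We minimise (1.2) by Nesterov's accelerated proximal gradient method, in the following form [5, Theorem 10.42].

*Let $E=f+h$ on a Euclidean space. Suppose that $h$ is convex and that $f$ is $\kappa^{-1}$-strongly convex with 1-Lipschitz gradient. Starting from $z^0=x^0$, set*
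$$
x^{t+1}=\operatorname{prox}_h\big(z^t-\nabla f(z^t)\big),\qquad z^{t+1}=x^{t+1}+\tfrac{\sqrt\kappa-1}{\sqrt\kappa+1}(x^{t+1}-x^t). \tag{3.2}
$$
*Then*
$$
E(x^t)-E(x^*)\le(1-\kappa^{-1/2})^t\Big(E(x^0)-E(x^*)+\tfrac1{2\kappa}|x^0-x^*|^2\Big). \tag{3.3}
$$

We use the norm $|x|_\Delta=(x\cdot\Delta x)^{1/2}$, take $f$ to be the quadratic term of (1.2), and start at $x^0=u$. The hypotheses on $f$ are then precisely **L**. Put
$$
w(x)=\Delta x+u-L(x-u).
$$
The proximal step in (3.2) is the inclusion $w_i(z^t)\in\Delta_ix_i^{t+1}+\partial\psi(x_i^{t+1})$. Writing $w_i(z^t)=j(1+\Delta_i)+r$ with $j\in\mathbb Z$ and $0\le r<1+\Delta_i$, its solution is
$$
x_i^{t+1}=j+\min\{r/\Delta_i,1\}.
$$

For the stopping rule, define
$$
Z_i=(1+\Delta_i)\mathbb Z+\{0,\Delta_i\},\qquad e_t=\sqrt{n\kappa}\;e^{-t/(2\sqrt\kappa)}.
$$
Let $\tau$ be the first $t$ with $\operatorname{dist}(w_i(x^t),Z_i)>\sqrt{\Delta_i}\,e_t$ for all $i$. Return
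$$
\{i:\ w_i(x^\tau)\bmod(1+\Delta_i)\in[0,\Delta_i)\}.
$$

**Theorem 3.2.** *Under **L**, the output has exactly the law (1.1), and*
$$
\mathbb P(\tau>t)\le4(n\kappa)^{3/2}e^{-t/(2\sqrt\kappa)}.
$$
*Each step uses one product with $L$ and $O(n)$ other operations. The expected number of steps is $O(\sqrt\kappa\log(n\kappa))$.*

*Proof.* *1. Error bound.* Since $u_i\in\partial\psi(1)$ and $\psi(1)=0$, we have $\psi(s)-u_is\ge-u_i$ for all $s$. Also $\psi(u_i)=0$. Hence
$$
E_u(u)-E_u(x^*)\le\sum_i(u_i-u_i^2)\le n/4.
$$
Strong convexity gives $\frac1{2\kappa}|x-x^*|_\Delta^2\le E_u(x)-E_u(x^*)$ for every $x$. Using this on both sides of (3.3), we obtain $|x^t-x^*|_\Delta\le e_t$.

Let $w^*=w(x^*)$. We have $w(x^t)-w^*=(\Delta-L)(x^t-x^*)$ and $\|\Delta^{-1/2}(\Delta-L)\Delta^{-1/2}\|\le1$. Therefore
$$
|w_i(x^t)-w_i^*|\le\sqrt{\Delta_i}\,e_t. \tag{3.4}
$$

*2. Correctness.* By (2.5), $w_i^*=\Delta_ip(v_i)+q(v_i)$. By (2.2), $i\in S(v)$ if and only if $w_i^*\bmod(1+\Delta_i)\in[0,\Delta_i)$. By (3.4), $w_i(x^\tau)$ and $w_i^*$ lie in the same component of $\mathbb R\setminus Z_i$. The output is thus $S(v)$.

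*3. Stopping time.* By Theorem 2.1, $w_i^*\bmod(1+\Delta_i)$ has density $K_{ii}/\Delta_i$ on $[0,\Delta_i)$ and density $1-K_{ii}$ on $[\Delta_i,1+\Delta_i)$. Assumption **L** implies
$$
(I+\Delta)^{-1}\le I-K\le(I+\Delta/\kappa)^{-1},
$$
so both densities are at most $\kappa/(1+\Delta_i)$.

If $\tau>t$, then $\operatorname{dist}(w_i^*,Z_i)\le2\sqrt{\Delta_i}\,e_t$ for some $i$. As $Z_i$ has two points per period,
$$
\mathbb P(\tau>t)\le\sum_i\frac{8\kappa\sqrt{\Delta_i}\,e_t}{1+\Delta_i}\le4n\kappa\,e_t .
$$

Finally, $w$ is affine, so $w(z^{t+1})$ is obtained from $w(x^{t+1})$ and $w(x^t)$ without a further product. ∎

## 4 Optimality

Any matrix can be read with $n$ products. The next result therefore shows that the better of this trivial bound and Theorem 3.2 is sharp up to a factor $O(\log n)$, even for approximate sampling.

**Theorem 4.1.** *There are absolute constants $c,C>0$ with the following property. If $\min\{n,\sqrt\kappa\}\ge C$, there is $b>0$ such that the following holds. Suppose that a randomised algorithm accesses $L$ only through adaptively chosen products, and samples (1.1) within total variation $1/10$ for every real symmetric $L$ with $\kappa^{-1}bI\le L\le bI$. Then for some such $L$ it uses at least $c\min\{n,\sqrt\kappa\}$ products in expectation.*

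We adapt the argument of Braverman, Hazan, Simchowitz and Woodworth [7], who showed that a few queries leave the smallest eigenvalue of a Wishart matrix undetermined. We need two facts about matrices with independent standard real Gaussian entries.

- For a $j\times j$ matrix $G$, $\mathbb P(\sqrt j\,\sigma_{\min}(G)\le s)\to1-e^{-s-s^2/2}$ as $j\to\infty$ [14].
- For a $2k\times k$ matrix, all singular values lie in $[0.4\sqrt k,\,2.5\sqrt k]$ with probability tending to one [10, Theorem II.13].

*Proof.* *1. The random instance.* Put $M=1400$,
$$
k=\big\lfloor\min\{n/2,\ \sqrt{\kappa/7}/M\}\big\rfloor,\qquad b=7Mk.
$$
By the choice of $C$, we may assume that $k$ is large. We work in dimension $2k$, since the instance can be padded with a block $bI$.

Let $X$ be a $2k\times k$ Gaussian matrix, and let
$$
L=MXX^{\mathsf T}+\varepsilon I,\qquad\varepsilon=(Mk)^{-1}.
$$
Call $X$ *good* if its singular values $\sigma_j$ lie in $[0.4\sqrt k,2.5\sqrt k]$. For good $X$ we have $\kappa^{-1}bI\le L\le bI$.

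For $|T|=k$, let $X[T]$ be the submatrix of rows in $T$. Almost surely all these matrices are invertible. By the Cauchy–Binet formula,
$$
\nu(T)=(\det X[T])^2/\det(X^{\mathsf T}X)
$$
is a probability measure on sets of size $k$. We have $\det L_T\ge M^k(\det X[T])^2$ and, for good $X$,
$$
\det(I+L)=(1+\varepsilon)^k\prod_{j=1}^k(1+\varepsilon+M\sigma_j^2)\le e^{14/M}M^k\det(X^{\mathsf T}X).
$$
So for good $X$, the law (1.1) is within total variation $1/100$ of $\nu$.

*2. An event that is unlikely for a correct sampler.* Consider
$$
\mathcal E=\big\{|S|\ne k\big\}\cup\big\{|S|=k,\ \sigma_{\min}(X[S])\le1/(3\sqrt k)\big\}.
$$
The quantity $(\det X[T])^2\|X[T]^{-1}\|_F^2$ is the sum of the squared minors of $X[T]$ of order $k-1$. Each such minor of $X$ occurs for $k+1$ sets $T$. Cauchy–Binet thus gives the known identity [4]
$$
\sum_T\nu(T)\|X[T]^{-1}\|_F^2=(k+1)\operatorname{Tr}(X^{\mathsf T}X)^{-1}.
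$$
Each diagonal entry of $(X^{\mathsf T}X)^{-1}$ is the reciprocal of a $\chi^2_{k+1}$ variable and has mean $1/(k-1)$. By Markov's inequality, if $S\sim\nu$ then
$$
\mathbb P(\mathcal E)\le\frac{k+1}{9(k-1)}.
$$

Suppose that the algorithm uses at most $k/2000$ products in expectation on every admissible input. Abort it, with output $\emptyset$, if it asks for more than $k/100$. We also count non-termination as output $\emptyset$. On admissible inputs this changes the output with probability at most $1/20$. For large $k$, the modified algorithm therefore satisfies
$$
\mathbb P(\mathcal E)\le\tfrac19+\tfrac1{100}+\tfrac1{10}+\tfrac1{20}+o(1)<0.28. \tag{4.1}
$$

*3. What the queries reveal.* Condition on the algorithm's own randomness. After it has returned $S$, make the additional query $D_Sa$ for each of its queries $a$. Let $V$ be the span of all queries. Then $\dim V\le k/50$, and
$$
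V=V_1\oplus V_2,\qquad V_1\subset\mathbb R^S,\quad V_2\subset\mathbb R^{S^c}.
$$

For each query $a$, reveal both $X^{\mathsf T}a$ and $X(X^{\mathsf T}a)$. These determine $La$. Put $U=X^{\mathsf T}V$. Conditionally on everything revealed, the block of $X$ with rows in $V^\perp$ and columns in $U^\perp$ is standard Gaussian. This follows by induction: in orthonormal bases determined by the past, each revelation exposes at most one row or column of the current block, and the other entries are independent of it.

*4. A square Gaussian block survives.* Suppose $|S|=k$, and write $\ominus$ for the relative orthogonal complement. Let $U_1=X^{\mathsf T}V_1$. The invertible matrix $X[S]$ restricts to a bijection
$$
B:U_1^\perp\to W:=\mathbb R^S\ominus V_1.
$$
Put $W'=W\ominus B(U\ominus U_1)$. This space is determined by the revealed data and lies in $V^\perp$. Its dimension is $j=\dim U^\perp\ge0.98k$, and $B^{\mathsf T}$ maps it into $U^\perp$. Hence
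$$
\sigma_{\min}(X[S])\le\sigma_{\min}(B)=\sigma_{\min}(B^{\mathsf T})\le\sigma_{\min}(G),
$$
where $G$ is the block of $X$ with rows in $W'$ and columns in $U^\perp$.

By Step 3, $G$ is conditionally a $j\times j$ Gaussian matrix. Since $\sqrt{0.98}/3>0.329$, we get
$$
\mathbb P(\mathcal E)\ge1-e^{-0.329-0.329^2/2}-o(1)>0.31 .
$$
This contradicts (4.1). ∎

## 5 Applications

### 5.1 Structured matrices

Theorems 3.1 and 3.2 give the following expected costs for one exact sample.

| Input | Expected operations |
|---|---|
| dense $L$ satisfying **L** | $O(n^2\sqrt\kappa\log(n\kappa))$ |
| $L$ satisfying **L**, with $m$ non-zero entries | $O(m\sqrt\kappa\log(n\kappa))$ |
| Toeplitz $K$ satisfying **K**, on a box of $n$ sites in $\mathbb Z^d$, $d$ fixed | $O(\delta^{-1}n\log^2n)$ |

The last row uses the fast Fourier transform and requires no decay assumption. In each case one step of the algorithm has parallel depth $O(\log n)$.

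### 5.2 Locality and a linear-cost sampler

We now add a geometric assumption.

**D.** The sites have positions $y_i\in\mathbb R^d$, with $r_{ij}=|y_i-y_j|\ge r_0>0$ for $i\ne j$, and $|K_{ij}|\le C_0e^{-\gamma_0r_{ij}}$ for some $\gamma_0>0$.

Fix $\ell\in\Lambda$ and let $B=\{i:r_{\ell i}\le R\}$. Under **K**, the equation $v^B+Q_B\,g(v^B)=2u|_B$ has a unique solution, which depends only on $K_B$ and $u|_B$.

**Theorem 5.1.** *Assume **K** and **D**. There are $C_1,\gamma_1>0$, depending only on $\delta,d,r_0,C_0,\gamma_0$, such that the following hold.*

*(i) For all $u$, $\ell$ and $R$, we have $|v_\ell-v_\ell^B|\le C_1e^{-\gamma_1R}$.*

*(ii) Suppose that the sites of $B$ can be listed at cost polynomial in $R$, and that each $K_{ij}$ can be computed to accuracy $\varepsilon$ at cost polynomial in $\log(1/\varepsilon)$, uniformly in $n$. Then one can decide whether $\ell\in S(v)$ at expected cost $O(1)$. In particular, an exact sample costs $O(n)$ in expectation.*

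*Proof.* *(i)* We use Combes–Thomas conjugation [17], in the matrix form found in [8, §2.2]. Let $W=\operatorname{diag}(e^{-\gamma r_{\ell i}})$. The Schur test gives
$$
\|WQW^{-1}-Q\|\le\max_i\sum_j2C_0e^{-\gamma_0r_{ij}}(e^{\gamma r_{ij}}-1).
$$
Since the sites are separated, the right side is at most $\delta$ for small $\gamma>0$, uniformly in $n$ and $\ell$. Every block of $WQW^{-1}$ then has norm at most $1-\delta$.

Subtracting the equations for $v$ and $v^B$ gives
$$
v|_B-v^B=-Q_B\big(g(v|_B)-g(v^B)\big)-Q_{B,B^c}\,g(v|_{B^c}).
$$
Let $e=|W_B(v|_B-v^B)|$. Because $g$ is 1-Lipschitz and bounded by one,
$$
e\le(1-\delta)e+\Big(\sum_{j\notin B}e^{-2\gamma r_{\ell j}}\Big)^{1/2}.
$$
As $|v_\ell-v^B_\ell|\le e$, the claim follows with $\gamma_1=\gamma/2$.

*(ii)* For $R=1,2,\dots$, run (3.1) on $B$, using entries of $K$ of accuracy $\frac12\delta e^{-R}|B|^{-3/2}$. Each step adds an error of at most $\delta e^{-R}$. Since $|B|=O(R^d)$, after $O(R)$ steps we know $v_\ell^B$ to within $e^{-R}$. By (i), we then know $v_\ell$ to within
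$$
\varepsilon_R=C_1e^{-\gamma_1R}+e^{-R}.
$$

Stop when the approximation is farther than $\varepsilon_R$ from $\mathbb Z$. It then determines $\lfloor v_\ell\rfloor$. Stage $R$ has polynomial cost, and by Theorem 2.1 it fails to stop with probability at most $4\varepsilon_R$. The expected cost is therefore bounded. Using the same $u$ for all $\ell$ produces the set $S(v)$. ∎

**Example 5.1.** Let $H$ be a real symmetric tight binding Hamiltonian with uniformly bounded entries and finite range, on separated sites in $\mathbb R^d$. At inverse temperature $\beta$ and chemical potential $\mu$, Wick's theorem shows that the occupied sites form a DPP with kernel
$$
K=(I+e^{\beta(H-\mu)})^{-1}.
$$
Assumption **K** holds with $\delta=(1+e^{\beta\|H-\mu\|})^{-1}$.

The Fermi function is analytic near the real axis, so polynomials in $H$ of degree $t$ approximate $K$ to within $Ce^{-ct}$. This gives both **D** and the required access to the entries. Theorem 5.1 thus yields an exact sampler of linear cost at each fixed positive temperature. If the hopping only decays exponentially, **D** follows from the resolvent estimate and contour formula of [8, §2.2], and part (i) still applies.

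## 6 Concluding remarks

For real kernels, sampling a DPP reduces to solving the staircase equation (2.3). For positive definite $L$ this is a convex minimisation problem, and it needs the same order of matrix–vector products as the standard bound for conjugate gradients.

We do not know whether the logarithm in Theorem 3.2 is necessary. For complex kernels, Appendix A gives an approximate sampler with larger exponents, and an exact analogue of (2.3) remains to be found. Processes conditioned on their size and processes in the continuum have not been treated here.

## Appendix A. Complex Hermitian kernels

A real change of variables cannot have a complex Jacobian matrix, so Section 2 does not apply directly. We combine two other ideas: a martingale localisation scheme, as in [9], and Lüscher's multiboson representation of a determinant [21], in its non-Hermitian form [6]. Here we also count a draw from a one-dimensional Gaussian law, possibly truncated, as one operation.

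**Theorem A.1.** *Let $K$ be Hermitian with $\delta I\le K\le(1-\delta)I$, let $\varepsilon\in(0,\frac12)$, and put $\lambda=\log(n/(\delta\varepsilon))$. The DPP with kernel $K$ can be sampled within total variation $\varepsilon$ using $O(\delta^{-3}\lambda^6)$ products with $K$, and $O(n)$ other operations per product.*

*Proof.* Let $J$ be an integer that is a sufficiently large multiple of $\lambda$, up to rounding. Put $\eta=1/(22\sqrt J)$ and $h=2\delta\eta$.

*1. Reduction to small matrices.* The polynomial $Z(s)=\det(I+\operatorname{diag}(s)Q)$ is affine in each variable and has real coefficients. It is positive on $[-1,1]^n$. By (2.1), the sign vector of the sample has law $2^{-n}Z(\sigma)$ on $\{\pm1\}^n$.

Under a reference law $\mathbb P_0$, let the variables $U_i^t$ be independent and uniform on $[-1,1]$. Define
$$
s^0=0,\qquad s_i^{t+1}=s_i^t+h\,d_i^tU_i^t,\qquad d_i^t=1-|s_i^t|.
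$$
With $\operatorname{sgn}0=1$, we have $d_i^{t+1}\le d_i^t(1-hU_i^t\operatorname{sgn}s_i^t)$. Since $\mathbb E_0\sqrt{1+hU_i^t}\le1-h^2/24$, it follows that
$$
\mathbb E_0d_i^t\le\mathbb E_0\sqrt{d_i^t}\le e^{-h^2t/24}.
$$
So the bounded martingale $s^t$ converges to a uniform sign vector $\sigma$.

Let $\mathbb P=Z(\sigma)\mathbb P_0$. Under $\mathbb P$, $\sigma$ has the desired law. The path of coordinate $i$ has density $1+\sigma_iQ_{ii}\le2$ relative to $\mathbb P_0$, so
$$
\mathbb P(\operatorname{sgn}s_i^t\ne\sigma_i)\le2\,\mathbb P_0(\operatorname{sgn}s_i^t\ne\sigma_i)=\mathbb E_0d_i^t.
$$
It therefore suffices to simulate $O(h^{-2}\lambda)=O(\delta^{-2}\lambda^2)$ steps and return the signs.

Because $Z$ is affine in each variable, $Z(s^t)$ is a $\mathbb P_0$-martingale. Under $\mathbb P$, the conditional density of $U=U^t$ given the past, relative to the uniform law, is thus
$$
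\frac{Z(s^{t+1})}{Z(s^t)}=\det(I+\operatorname{diag}(U)A),\qquad A=h\operatorname{diag}(d^t)\,Q\,(I+\operatorname{diag}(s^t)Q)^{-1}. \tag{A.1}
$$
Here $\|A\|\le\eta$.

*2. Auxiliary Gaussian fields.* Put $Y=\operatorname{diag}(U)A$, $N=2J+1$ and $z_k=e^{2\pi ik/N}$. The polynomial $z\mapsto\det(I+zY)$ has real coefficients, since $Z$ does. The identity $\prod_{k=0}^{N-1}(I+z_kY)=I+Y^N$ gives
$$
\det(I+Y)\prod_{k=1}^J|\det(I+z_kY)|^2=1+O(n2^{-N}).
$$
Hence, up to total variation $O(n2^{-N})$, (A.1) is the $U$-marginal of the density proportional to
$$
\exp\Big(-\sum_{i=1}^n\sum_{k=1}^J\big|\phi_{k,i}+z_kU_i(A\phi_k)_i\big|^2\Big),\qquad U\in[-1,1]^n,\quad \phi_k\in\mathbb C^n .
$$

We apply the two-block Gibbs sampler [16] to this density. Given $U$, set $\phi_k=(I+z_kY)^{-1}\zeta_k$, with independent standard complex Gaussian vectors $\zeta_k$. Given the fields, the $U_i$ are independent, with densities proportional to $e^{-a_it^2-b_it}$ on $[-1,1]$, where
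$$
a_i=\sum_k|(A\phi_k)_i|^2,\qquad b_i=2\operatorname{Re}\sum_kz_k\overline{\phi_{k,i}}(A\phi_k)_i .
$$

*3. One-dimensional stability.* Let $\rho\propto e^{-at^2-bt}$ be a density on $[-1,1]$ with $a\ge0$, and let $F$ be its distribution function. Up to sign, the derivatives of $F(x)$ in $a$ and $b$ are the covariances of $\mathbf 1_{t\le x}$ with $t^2$ and $t$. They are thus bounded by $2\min\{F(x),1-F(x)\}$. By unimodality, this is at most $4\rho(x)$.

Consequently, changing $(a,b)$ to $(a',b')$ moves each quantile by at most $4(|a-a'|+|b-b'|)$. Differentiating $\rho$ shows that it changes the law by at most $|a-a'|+|b-b'|$ in total variation.

*4. Contraction.* Run one sweep from $U$ and one from $U'$, with the same $\zeta_k$. The inverses $(I+z_kY)^{-1}$ have norm at most 2, and the rows of $A$ have norm at most $\eta$. The resolvent identity therefore gives
$$
(\mathbb E|\phi_k-\phi_k'|^2)^{1/2}\le4\|\operatorname{diag}(U-U')A\|_F\le4\eta|U-U'|.
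$$
The corresponding bound for $A(\phi_k-\phi'_k)$ has one more factor $\eta$.

We also have $\mathbb E|\phi_{k,i}|^2\le4$ and $\mathbb E|(A\phi_k)_i|^2\le4\eta^2$, and likewise for the primed fields. Centred circular Gaussian variables satisfy $\mathbb E|\xi\xi'|^2\le2\,\mathbb E|\xi|^2\,\mathbb E|\xi'|^2$. Expanding the differences of products, we obtain
$$
(\mathbb E|a-a'|^2)^{1/2}+(\mathbb E|b-b'|^2)^{1/2}\le\sqrt2\,J(16\eta^3+32\eta^2)|U-U'|\le\tfrac18|U-U'|.
$$

By Step 3, coupling the new $U_i$ through their quantiles halves the root mean square distance in each sweep. Start one copy in equilibrium, and use the total variation bound of Step 3 in a final sweep. After $t+1$ sweeps, the other copy is within $n2^{-t}$ of equilibrium. So $O(\lambda)$ sweeps suffice for each instance of (A.1).

*5. Cost.* Replace the inverse in (A.1) by $O(\lambda/\delta)$ terms of its Neumann series, and each $(I+z_kY)^{-1}$ by $O(\lambda)$ terms. This perturbs the linear maps $\zeta_k\mapsto\phi_k$ and $\zeta_k\mapsto A\phi_k$ by at most $e^{-C\lambda}$ in norm, with $C$ as large as we wish. By Step 3, the law of a sweep changes by $O(nJe^{-C\lambda})$.

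With suitable constants, all the errors above sum to at most $\varepsilon$. Each sweep uses $O(J\lambda^2/\delta)$ products with $K$, and there are $O(\delta^{-2}\lambda^3)$ sweeps in total. ∎
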